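# Sudakov minoration and a majorizing measure theorem for all log-concave vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Sudakov minoration conjecture of Latała and of Mendelson, Milman and Paouris, in both its primal and its dual form. We also show that a symmetric log-concave vector dominates, in the convex order and up to a universal constant, every centered vector whose one-dimensional marginals have smaller moments. This gives a two-sided majorizing measure formula for the expected supremum of every symmetric log-concave process. No independence or unconditionality is assumed.

## 1. Introduction

Majorizing measure theorems such as Bednorz's [B] bound the supremum of a process using only the distributions of its increments. The central question is when such one-dimensional information determines the expected supremum. Talagrand proved that it does for Gaussian processes [T1], and Bednorz and Latała settled the case of Bernoulli processes [BL]. We answer the question for $(\langle t,X\rangle)_{t\in T}$, where $X$ is any symmetric log-concave vector.

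Throughout, $X$ is a log-concave random vector in $\mathbb R^n$ with law $\mu$, and $\Lambda(t)=\log \mathbf Ee^{\langle t,X\rangle}$. The letters $c,C,C_1,\dots$ denote positive universal constants. The barycenter of a measure $\nu$ is $\bar\nu$, and $\mathrm{KL}$ is relative entropy.

**Theorem 1 (Sudakov minoration).** Let $p\ge1$ and let $T\subset\mathbb R^n$ be finite with $|T|\ge e^p$. If $\|\langle s-t,X\rangle\|_p\ge\delta$ for all distinct $s,t\in T$, then
$$\mathbf E\max_{s,t\in T}\langle s-t,X\rangle\ge c\delta .$$

Let $Z_p$ be the centroid body, whose support function is $t\mapsto\|\langle t,X\rangle\|_p$.

**Theorem 2 (dual Sudakov minoration).** Let $X$ be symmetric, $p\ge1$, and let $K$ be a symmetric convex body with $\mu(K)\ge e^{-p}$. Then $\mu(b+CK)\ge e^{-Cp}$ for all $b\in cZ_p$. Consequently $Z_p$ is covered by $e^{Cp}$ translates of $CK$.

**Theorem 3 (comparison).** Let $X$ be symmetric. Let $Y$ be any centered random vector with $\|\langle t,Y\rangle\|_p\le\|\langle t,X\rangle\|_p$ for all $t$ and all $p\ge1$. Then
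$$\mathbf E\phi(Y)\le\mathbf E\phi(CX)\qquad\text{for every convex }\phi:\mathbb R^n\to\mathbb R .$$

For a probability measure $m$ on $\mathbb R^n$ put
$$\|t\|_m=\inf\Big\{r\Big(1+\mathrm{KL}(\pi\|m)+\int\Lambda\,d\pi\Big):\ r>0,\ \pi\text{ a probability measure},\ t=r\bar\pi\Big\}.$$

**Theorem 4 (majorizing measures).** If $X$ is symmetric and $T$ is finite and nonempty, then
$$c\,\inf_m\max_{s,t\in T}\|s-t\|_m\ \le\ \mathbf E\max_{s,t\in T}\langle s-t,X\rangle\ \le\ 2\inf_m\max_{s,t\in T}\|s-t\|_m .$$

### Previous results

Theorem 1 was conjectured by Latała [L2] and by Mendelson, Milman and Paouris [MMP]. It was known for independent coordinates [T2, L1] and for certain invariant laws [L2]. For general $X$ it was known when $|T|\ge e^{e^p}$, or with a constant depending on the dimension [L2]. Bednorz, Martynek and Meller recently proposed a proof for unconditional vectors [BMM].

The covering statement of Theorem 2 was conjectured in [MMP] under the stronger hypothesis $\mu(K)\ge1/e$. It was proved there for ellipsoids and, up to logarithmic factors, for cubes.

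For Gaussian $X$, Theorem 3 is the subgaussian comparison theorem [T1, vH]. Two-sided descriptions of suprema are known for independent symmetric coordinates with log-concave tails [T2, L1, BL, HWW]. Already in that class the usual chaining functional can be too large by an unbounded factor [HWW], so Theorem 4 must use a different functional. For general log-concave $X$, Zhang [Z] recently proved the comparison of weak and strong moments. That result bounds high moments of a norm in terms of its mean, whereas our results bound the mean from below.

### Method and credits

Two ingredients are borrowed, and I prove the forms needed here.

- Section 3 follows the moment-coordinate method of OpenAI's proof of the logarithmic Brunn–Minkowski inequality [O], including its tensor estimate and density argument. A centered version of that inequality appears in [C]. I claim no novelty for Section 3.
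- Lemma 4.1 is a variant of [Z, Proposition 2.2], whose resampling step comes from [HWW].

Fixing the law of the index goes back to Fernique. Its use with rate–distortion functions follows J. Liu; see [vH, HWW].

The new steps are a dimension-free shift inequality (Section 4), a rate–distortion bound obtained from a Markov chain on transport cells (Sections 5 and 6), and an extremal argument that turns this single-scale bound into Theorem 3 (Section 7). The Gaussian and Bernoulli theorems are not used.

## 2. Preliminaries

### Regularization

Theorem 1 for $X$ follows from Theorem 1 for $X-X'$, where $X'$ is an independent copy [L2, Lemma 2.1]. So let $\mu$ be symmetric. Passing to the span of its support, we may assume it has a density.

Call $\mu=e^{-V}dx$ *regular* if $V$ is even and smooth and $\nabla^2V$ lies between two positive multiples of the identity. The measures $\mu_\eta\propto e^{-\eta|x|^2}(\mu*N(0,\eta I))$ are regular. As $\eta\to0$ they converge to $\mu$ in total variation and with all moments. It therefore suffices to prove Theorems 1 and 2 for regular measures.

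**We assume $\mu$ is regular through Section 6.** Then $\Lambda$ and its Legendre transform $\Lambda^*$ are smooth and even, and lie between positive multiples of $|x|^2$.

### Entropy

Write $H(\nu)=\mathrm{KL}(\nu\|\mu)$, and let $I$ denote mutual information. The sublevel sets of $H$ are compact in the Wasserstein metric $W_1$, and $\Lambda^*(b)=\min\{H(\nu):\bar\nu=b\}$. We use the Gibbs variational principle and the chain rule
$$\mathbf EH(\mathrm{Law}(Z\mid W))=H(\mathrm{Law}\,Z)+I(Z;W).\tag{2.1}$$
By McCann's displacement convexity [M], any $\nu_0,\nu_1$ of finite entropy have a coupling $(Z_0,Z_1)$ such that the *interpolants* $\nu_s=\mathrm{Law}((1-s)Z_0+sZ_1)$ satisfy
$$H(\nu_s)\le(1-s)H(\nu_0)+sH(\nu_1),\qquad 0\le s\le1.\tag{2.2}$$

Let $\mathcal Z_p=\{\Lambda^*\le p\}$. Its support function is $|t|_p=\inf_{\lambda>0}(p+\Lambda(\lambda t))/\lambda$. By convexity of $\Lambda^*$,
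$$\langle t,\bar\nu\rangle\le|t|_p\,(1+H(\nu)/p).\tag{2.3}$$
For $p\ge1$ we have, even without regularity,
$$c\|\langle t,X\rangle\|_p\le|t|_p\le C\|\langle t,X\rangle\|_p.\tag{2.4}$$
The right inequality follows by expanding the exponential and using the standard log-concave moment bound $\|\xi\|_q\le C(q/p)\|\xi\|_p$ for $q\ge p$. The left inequality remains true with $X$ replaced by any $Y$ such that $\mathbf Ee^{\langle v,Y\rangle}\le3e^{\Lambda(v)}$ for all $v$. Indeed, Chernoff's bound gives $\mathbf P(|\langle t,Y\rangle|>s|t|_p)\le6e^{-sp}$ for $s\ge1$.

### Couplings

The letter $U$ always denotes a finitely valued random vector. Define
$$\mathcal T(U,\nu)=\max_{Z\sim\nu}\mathbf E\langle U-\mathbf EU,Z\rangle,\qquad \mathcal F(U)=\min_\nu\{H(\nu)+\mathcal T(U,\nu)\},$$
where the maximum is over couplings. Both quantities are nonnegative and depend only on the law of $U$, so we also apply them to laws. We write $\mathcal F(U\mid W)$ for $\mathcal F$ of the conditional law.

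Both are concave in the law of $U$, and $\mathcal F(\lambda U)\le\lambda\mathcal F(U)$ for $\lambda\ge1$. Gluing couplings gives
$$\mathcal T(U,\nu_s)\le(1-s)\mathcal T(U,\nu_0)+s\mathcal T(U,\nu_1).\tag{2.5}$$

Let $U$ take distinct values $u_i$ with probabilities $\rho_i>0$. For a vector $a=(a_i)$ put
$$\Phi_a(z)=\max_i(\langle u_i,z\rangle-a_i),\qquad \Omega_i(a)=\{z:\Phi_a(z)=\langle u_i,z\rangle-a_i\}.$$
For $\nu$ of finite entropy, Kantorovich duality says
$$\max_{Z\sim\nu}\mathbf E\langle U,Z\rangle=\min_a\Big\{\int\Phi_a\,d\nu+\sum_i\rho_ia_i\Big\}.\tag{2.6}$$
For an optimal $a$ we have $\nu(\Omega_i(a))=\rho_i$, and the unique optimal coupling has $U=u_i$ when $Z\in\Omega_i(a)$. In this coupling set
$$B=\mathbf E[Z\mid U]-\bar\nu,$$
and let $B_i$ be its value on $\{U=u_i\}$. We need three consequences.

**(T1)** The gradient of $\mathcal T(U,\nu)$ with respect to $u_i$ is $\rho_iB_i$. This follows from uniqueness of the optimal coupling.

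**(T2)** Let $W$ be finitely valued and conditionally independent of $Z$ given $U$. Let $\rho_W,\nu_W$ be the conditional laws of $U,Z$ given $W$. The conditional coupling still respects the cells, so it is optimal. Hence
$$\mathbf EH(\nu_W)=H(\nu)+I(U;W),\qquad \mathbf E\mathcal T(\rho_W,\nu_W)=\mathbf E\langle U-\mathbf E[U\mid W],B\rangle .$$

**(T3)** Suppose $\mathbf EU=0$ and $\nu$ attains $\mathcal F(U)$. Normalize the optimal $a$ by $\sum\rho_ia_i=0$. Then $\Phi_a\ge0$, and $\mathcal T(U,\sigma)\le\int\Phi_a\,d\sigma$ for every $\sigma$, with equality at $\nu$. Thus $\nu$ minimizes $H(\sigma)+\int\Phi_a\,d\sigma$, which means
$$d\nu=e^{\mathcal F(U)-\Phi_a}d\mu.$$

Our main technical result concerns the rate–distortion function
$$\mathcal R(U)=\inf_{\hat U}\{I(U;\hat U)+\mathbf E\Lambda(U-\hat U)\},$$
where $\hat U$ ranges over finitely valued vectors coupled with $U$.

**Theorem 5.** $\mathcal R(U)\le C_2\,\mathcal F(U)$ for every $U$.

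## 3. Geometric interpolation of radii

Fix a convex body $K$ with $0$ in its interior, not necessarily symmetric. Put
$$J(b,r)=\min\{H(\nu):\ \bar\nu=b,\ \nu(b+rK)=1\}.$$

**Proposition 3.1.** The function $(b,\ell)\mapsto J(b,e^\ell)$ is convex.

In the next lemma expectations are with respect to $\nu$, and $\delta w=\langle\nabla F,w\rangle-\operatorname{div}w$ is the adjoint of the gradient.

**Lemma 3.2.** Let $\nu=e^{-F}dx$ be a centered probability measure, with $F$ smooth and $\gamma I\le\nabla^2F\le\gamma^{-1}I$ for some $\gamma>0$. Let $\psi$ be smooth with $0\le\nabla^2\psi\le\nabla^2F$. There is a linear space $\mathcal W$ of smooth compactly supported vector fields with the following properties.

1. $\delta\mathcal W$ is a dense subspace of the orthogonal complement of the affine functions in $L^2(\nu)$.
2. For $w\in\mathcal W$ and $\alpha\in\mathbb R$,
$$2\alpha\,\mathbf E\langle\nabla\psi,w\rangle\le\alpha^2\,\mathbf E\langle\nabla\psi,x\rangle+\mathbf E(\delta w)^2-\mathbf E\nabla^2F(w,w).\tag{3.1}$$

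*Proof.* **Step 1: the moment map.** There is a smooth convex $\varphi$ with $0<\nabla^2\varphi\le(4/\gamma)I$ such that $\nabla\varphi$ is a diffeomorphism of $\mathbb R^n$ pushing $e^{-\varphi}dy$ to $\nu$.

To see this, condition $\nu$ on the ball of radius $j$ and recenter it. By [K, Section 1, Proposition 3.1 and Remark 3.5], the resulting measure is the image under $\nabla\varphi_j$ of a centered density $e^{-\varphi_j}$, where $\varphi_j$ is smooth and convex and $\nabla^2\varphi_j\le(4/\gamma)I$. The proof of [K, Lemma 2.3] gives
$$\varphi_j(y)\ge\varphi_j(0)-2n+\theta|y|,$$
with $\theta>0$ independent of $j$. Together with the Hessian bound and $\int e^{-\varphi_j}=1$, this bounds $\nabla\varphi_j(0)$ and $\varphi_j(0)$. So a subsequence converges in $C^1_{\rm loc}$ to a function $\varphi$ whose gradient pushes $e^{-\varphi}dy$ to $\nu$.

The Monge–Ampère equations for the $\varphi_j$ and the upper Hessian bound give locally uniform positive lower Hessian bounds. Thus $\varphi$ is a strictly convex $C^{1,1}$ solution of $\det\nabla^2\varphi=e^{F(\nabla\varphi)-\varphi}$. It is smooth by Caffarelli's interior regularity [Ca] and Schauder estimates. The range of $\nabla\varphi$ is the interior of the domain of $\varphi^*$. This convex set has full $\nu$-measure, so it is $\mathbb R^n$.

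Set $\tau(x)=\nabla^2\varphi(y)$ at $x=\nabla\varphi(y)$. Repeated indices are summed. Integration by parts in $y$ and the chain rule give
$$\delta(\tau_{\cdot i})=x_i,\qquad \tau_{kl}\,\partial_l\tau_{ij}=\varphi_{ijk}.\tag{3.2}$$
The last tensor is fully symmetric. The operator
$$\mathcal Au=\delta(\tau\nabla u)=\langle x,\nabla u\rangle-\operatorname{tr}(\tau\nabla^2u)$$
is symmetric on $C_c^\infty\subset L^2(\nu)$.

**Step 2: the fields.** For $u\in C_c^\infty$ put
$$Q=\nabla^2u,\qquad P=\tau Q,\qquad M=\tau Q\tau,\qquad w_i=\delta(M_{\cdot i}).$$
Let $\mathcal W$ consist of these fields $w$. By (3.2),
$$w_i=\tau_{il}\,(x_ju_{jl}-\tau_{jk}u_{jkl})-\varphi_{ijk}u_{jk}=\tau_{il}\,\partial_l(\mathcal Au-u).$$
Consequently
$$\delta w=\mathcal A(\mathcal A-1)u,\qquad \mathbf E[\mathcal Au\,(\mathcal Au-u)]=\mathbf E\langle w,\nabla u\rangle=\mathbf E\operatorname{tr}P^2.\tag{3.3}$$
Since $\mathbf E\,\delta w=0$ and $\mathbf E\,x_i\delta w=\mathbf Ew_i=0$, the function $\delta w$ is orthogonal to affine functions.

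**Step 3: the inequality.** Let $N_{il}=\partial_lw_i$. The commutation rule
$$\partial_l\delta v=\delta(\partial_lv)+F_{lk}v_k\tag{3.4}$$
gives $\mathbf E(\delta w)^2-\mathbf E\nabla^2F(w,w)=\mathbf E\operatorname{tr}N^2$. Since $w$ is a gradient in the variable $y$, the matrix $N\tau$ is symmetric. So is $P\tau$. Therefore $\operatorname{tr}(N-P)^2\ge0$.

Put $\Gamma=\mathbf E\operatorname{tr}(\nabla^2F\,\tau Q\tau Q\tau)\ge0$. Apply (3.4) to $M_{\cdot i}$ and pair with $P_{li}$. Then apply it to $\tau_{\cdot i}$ and pair with $(P^2)_{li}$. This gives
$$\mathbf E\operatorname{tr}NP=\mathbf E[\partial_kP_{li}\,\partial_lM_{ki}]+\Gamma,\qquad \mathbf E\operatorname{tr}P^2=\mathbf E[\partial_k(P^2)_{li}\,\partial_l\tau_{ki}]+\Gamma .$$
Hence
$$\mathbf E\operatorname{tr}N^2\ge\Gamma+\mathbf E\big[2\,\partial_kP_{li}\,\partial_lM_{ki}-\partial_k(P^2)_{li}\,\partial_l\tau_{ki}\big].\tag{3.5}$$

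The bracket is invariant under linear changes of coordinates. To evaluate it at a point, we may thus assume $\tau=I$ there. Put
$$R_{kli}=u_{kli},\qquad S_{kli}=\varphi_{klj}Q_{ji},\qquad S'_{kli}=S_{lik}.$$
Then $\partial_kP_{li}=(R+S)_{kli}$ and $\partial_lM_{ki}=(R+S+S')_{kli}$, while
$$\partial_k(P^2)_{li}\,\partial_l\tau_{ki}=2\langle R,S\rangle+|S|^2+\langle S,S'\rangle .$$
The full symmetrization $S^\circ$ of $S$ satisfies $3|S^\circ|^2=|S|^2+2\langle S,S'\rangle$. So the bracket in (3.5) equals
$$2|R|^2+4\langle R,S\rangle+|S|^2+\langle S,S'\rangle=2|R+S^\circ|^2+\tfrac16|S-S'|^2\ge0 .$$
Thus $\mathbf E\operatorname{tr}N^2\ge\Gamma$. By Cauchy–Schwarz and $0\le\nabla^2\psi\le\nabla^2F$,
$$(\mathbf E\langle\nabla\psi,w\rangle)^2=(\mathbf E\operatorname{tr}(\nabla^2\psi\,M))^2\le\Gamma\;\mathbf E\operatorname{tr}(\nabla^2\psi\,\tau)=\Gamma\;\mathbf E\langle\nabla\psi,x\rangle .$$
This proves (3.1).

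**Step 4: density.** Let $g\in L^2(\nu)$ be orthogonal to $\delta\mathcal W$. By (3.3) and elliptic regularity, $g$ is smooth and $k=\mathcal Ag$ satisfies $\mathcal Ak=k$. We show that $g$ is affine.

Write $|v|_\tau^2=\langle\tau v,v\rangle$. Let $\chi(x)=\chi_0(x/r)$, where $r\ge1$ and $\chi_0$ is a smooth compactly supported cutoff with values in $[0,1]$, equal to $1$ on the unit ball. Since $\tau$ is bounded, $|\nabla\chi|_\tau$ and $\mathcal A\chi$ are bounded uniformly in $r$. They vanish on $\{|x|<r\}$. For smooth $h$ and $\zeta\in C_c^\infty$,
$$\mathbf E|\nabla(\zeta h)|_\tau^2=\mathbf E\,\zeta^2h\,\mathcal Ah+\mathbf E\,h^2|\nabla\zeta|_\tau^2.\tag{3.6}$$
Taking $h=k$ and $\zeta=\chi^3$ bounds $\|\chi^3|\nabla k|_\tau\|_2$ by a multiple of $\|\chi^2k\|_2$. The product rule then gives $\|\mathcal A(\chi^4k)\|_2\le C_\nu\|\chi^2k\|_2$, with $C_\nu$ independent of $r$. Therefore
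$$\|\chi^2k\|_2^2=\mathbf E\,g\,\mathcal A(\chi^4k)\le C_\nu\|g\|_2\|\chi^2k\|_2,$$
and $k\in L^2$.

Now let $h$ be $k$ or $g-k$, so that $h\in L^2$ and $\mathcal Ah$ is $h$ or $0$. By (3.6), $|\nabla h|_\tau\in L^2$. Hence $\mathcal A(\chi h)\to\mathcal Ah$ in $L^2$ as $r\to\infty$. Applying (3.3) to $u=\chi h$ gives $\mathbf E\operatorname{tr}(\tau\nabla^2(\chi h))^2\to0$, so $\nabla^2h=0$. Thus $g$ is affine. ∎

*Proof of Proposition 3.1.* Choose a smooth convex $\psi_0\ge0$ with bounded Hessian and zero set $K$. A rapidly convergent sum of smooth penalties for countably many supporting half-spaces will do. For $\psi=j\psi_0$ put
$$J_\psi(b,\ell)=\min_{\bar\nu=b}\Big\{H(\nu)+\int\psi(e^{-\ell}(x-b))\,d\nu\Big\}.$$
By compactness, $J_\psi(b,\ell)\uparrow J(b,e^\ell)$ as $j\to\infty$. It suffices to prove that $J_\psi$ is convex. The Gibbs principle gives
$$J_\psi(b,\ell)=\max_t\Big(-\log\int e^{\langle t,x\rangle-F(x)}dx\Big),\qquad F(x)=V(x+b)+\psi(e^{-\ell}x).$$
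At the maximizer, $\nu\propto e^{\langle t,x\rangle-F}dx$ is centered. Differentiate twice along a line with velocity $(v,\alpha)$, using the implicit function theorem for $t$. We get
$$\ddot J_\psi=\mathbf E\ddot F-\|\Pi\dot F\|_2^2,$$
where $\Pi$ projects onto the orthogonal complement of the affine functions in $L^2(\nu)$.

At the point in question, rename $V(\cdot+b)$ as $V$ and $\psi(e^{-\ell}\cdot)$ as $\psi$. Then
$$\dot F=\langle\nabla V,v\rangle-\alpha\langle\nabla\psi,x\rangle,\qquad \ddot F=\nabla^2V(v,v)+\alpha^2\nabla^2\psi(x,x)+\alpha^2\langle\nabla\psi,x\rangle .$$
For $w\in\mathcal W$,
$$2\mathbf E\,\dot F\,\delta w=2\mathbf E\big[\nabla^2V(v,w)-\alpha\nabla^2\psi(x,w)-\alpha\langle\nabla\psi,w\rangle\big]\le\mathbf E\ddot F+\mathbf E(\delta w)^2 .$$
Here we completed squares in the first two terms and used (3.1) for the third. Letting $\delta w\to\Pi\dot F$ gives $\|\Pi\dot F\|_2^2\le\mathbf E\ddot F$. ∎

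## 4. The shift inequality

**Lemma 4.1.** Let $H(\nu_0),H(\nu_1)\le p$ and $|U|_p\le1$ almost surely. For every coupling of $U$ with $Z\sim\nu_1$,
$$\mathbf E\langle U,Z\rangle\le3\,\mathcal T(U,\nu_0)+10 .$$

*Proof.* Let $\Psi_j(R)=\sup\{\mathbf E\langle U,Z\rangle:Z\sim\nu_j,\ I(U;Z)\le R\}$. For $R\ge8p$, take $Z_j\sim\nu_j$ with $I(U;Z_0)\le R/2$ and $I(U;Z_1)\le2R$. Conditionally on $U$, couple them as in (2.2), and set $M=\frac34Z_0+\frac14Z_1$. By (2.1),
$$I(U;M)\le p+7R/8\le R.$$
Draw $U'$ from $\mathrm{Law}(U\mid M)$, independently of everything else given $M$. Then $\mathbf E\langle U',M\rangle=\mathbf E\langle U,M\rangle$, and $I(U';Z_j)\le R$ by data processing. Hence
$$3\Psi_0(R/2)+\Psi_1(2R)\le3\Psi_0(R)+\Psi_1(R).$$
The functions $\Psi_j$ are eventually constant. Summing over $R=8p,16p,\dots$ gives
$$\Psi_1(\infty)-\Psi_1(8p)\le3(\Psi_0(\infty)-\Psi_0(0))=3\mathcal T(U,\nu_0).$$
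Finally, $\Psi_1(8p)\le10$ by (2.3), applied conditionally on $U$, and (2.1). ∎

**Proposition 4.2.** Let $K$ and $J$ be as in Section 3, and let $p\ge1$. If $J(b_0,1)\le p$ for some $b_0$, then $J(b,213)\le7p$ for every $b\in\mathcal Z_p$.

*Proof.* Call $h\ge1$ *admissible* if $J(\cdot,h)\le7p$ on $\mathcal Z_p$. Some $h$ is admissible. Indeed, $J(\cdot,h)$ is convex and decreases pointwise to $\Lambda^*$ as $h\to\infty$, and $\mathcal Z_p$ lies in a polytope with vertices in $\mathcal Z_{2p}$.

We show that if $h$ is admissible, then so is $3+30\max(7,\log h)$. Finitely many iterations of this map reach $213$.

Put $s=1/\max(7,\log h)$. Since $h^s\le e$, Proposition 3.1 gives
$$J((1-s)b_0+sx,\,e)\le(1-s)p+7sp\le2p\qquad(x\in\mathcal Z_p).\tag{4.1}$$

**A decomposition.** Fix $b\in\mathcal Z_p$ and a vector $Z$ with $\mathbf EZ=b$ and $H(\mathrm{Law}\,Z)\le p$. Let $\nu_0$ attain $J(b_0,1)$. Let $\mathcal D$ be the set of centered $K$-valued functions of $Z$. It is convex and weakly compact in $L^2$.

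If $U$ is a finitely valued function of $Z$ with $|U|_p\le1$, couple it optimally with $Z_0\sim\nu_0$. Then $d=\mathbf E[Z_0-b_0\mid U]$ belongs to $\mathcal D$, and Lemma 4.1 gives $\mathbf E\langle U,Z-3d\rangle\le10$. By the minimax theorem, a single $d\in\mathcal D$ works for all such $U$.

Thus $v=Z-3d$ has expected norm at most $10$ in the norm with unit ball $\mathcal Z_p$. Let $N$ be the least positive integer with $v\in N\mathcal Z_p$. Then $\mathbf EN\le11$, so the Shannon entropy of $N$ is at most $1+\log11<4$.

**Encoding $v$.** Given $Z$, draw $Y$ from the unique minimizer in (4.1) with $x=-v/N$. Then
$$Y=(1-s)b_0-sv/N+\xi,\qquad \xi\in eK,\quad\mathbf E[\xi\mid Z]=0.$$
By (2.1), $I(Z;Y)\le2p$. So $W=(Y,N)$ satisfies $I(Z;W)\le6p$. Put $y(W)=(N/s)((1-s)b_0-Y)$. Then
$$Z=y(W)+3d+(N/s)\xi\ \in\ y(W)+(3+eN/s)K,\qquad \mathbf Ey(W)=b .$$

**Averaging.** The function
$$\tilde J(b,y,r)=\inf\{H(\nu):\bar\nu=b,\ \nu(y+rK)=1\}$$
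is convex by (2.2), and lower semicontinuous by compactness. Jensen's inequality and (2.1) give
$$\tilde J\big(b,b,3+e\,\mathbf EN/s\big)\le\mathbf EH(\mathrm{Law}(Z\mid W))\le7p .$$
Since $e\,\mathbf EN\le30$, we obtain $J(b,3+30/s)\le7p$. ∎

*Proof of Theorem 2.* The measure $\mu(\cdot\mid K)$ shows that $J(0,1)\le p$. Proposition 4.2 gives $\mu(b+213K)\ge e^{-7p}$ for $b\in\mathcal Z_p$. A maximal disjoint family of such translates has at most $e^{7p}$ members. The translates of $426K$ with the same centers cover $\mathcal Z_p$. Now use (2.4). ∎

We need the shift inequality in a homogeneous form.

**Corollary 4.3.** For every $U$ and $b$ there is $\sigma$ with $\bar\sigma=b$ and
$$H(\sigma)+\mathcal T(U,\sigma)\le220\,(\mathcal F(U)+\Lambda^*(b)).$$

*Proof.* Assume $\mathbf EU=0$. Let $G(b)$ be the minimum of the left side subject to $\bar\sigma=b$. It is convex by (2.2) and (2.5).

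Put $q=1+\mathcal F(U)+\Lambda^*(b)$ and take $\Phi_a$ from (T3). Then
$$\mu(\Phi_a\le q)\ge e^{-\mathcal F(U)}-e^{-q}>e^{-q}.$$
Choose a convex body $K_0\subset\{\Phi_a\le q\}$ with $\mu(K_0)\ge e^{-q}$, and let $b_0$ be the barycenter of $\mu(\cdot\mid K_0)$. Apply Proposition 4.2 to $K=K_0-b_0$. It gives $\sigma$ with $\bar\sigma=b$ and $H(\sigma)\le7q$, supported on a translate of $213K_0$. Since $\mathcal T$ is translation invariant and homogeneous, (T3) gives $\mathcal T(U,\sigma)\le213q$. Thus $G(b)\le220q$.

To remove the additive $1$, apply this bound to $\mu^{\otimes N}$, to $N$ independent copies $\mathbf U=(U_1,\dots,U_N)$ of $U$, and to $(b,\dots,b)$. Since $\mathcal F(\mathbf U)\le N\mathcal F(U)$, we get $\sigma=\mathrm{Law}(Z_1,\dots,Z_N)$ with $\mathbf EZ_k=b$ and
$$H(\sigma)+\mathcal T(\mathbf U,\sigma)\le220\,(1+N\mathcal F(U)+N\Lambda^*(b)).$$
Let $\sigma_k=\mathrm{Law}(Z_k\mid Z_1,\dots,Z_{k-1})$. The chain rule gives $H(\sigma)=\sum_k\mathbf EH(\sigma_k)$. Couple each $U_k$ optimally with $\sigma_k$, conditionally on the past. The resulting $U_k$ are independent copies of $U$, so $\mathcal T(\mathbf U,\sigma)\ge\sum_k\mathbf E\mathcal T(U,\sigma_k)$. The left side is therefore at least $\sum_k\mathbf EG(\bar\sigma_k)\ge NG(b)$. Divide by $N$ and let $N\to\infty$. ∎

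## 5. A Markov chain on the transport cells

Fix $\varepsilon=1/200$. Call $U$ *stable* if
$$\mathcal F(U)\le\varepsilon I(U;W)+\mathbf E\mathcal F(U\mid W)$$
for every finitely valued $W$ coupled with $U$. Put $C_1=4400$.

**Proposition 5.1.** Let $U$ be stable, let $\nu$ attain $\mathcal F(U)$, and let $B$ be defined by their optimal coupling. For every $\lambda\ge10$,
$$\mathcal T(U,\nu)\le\frac{C_1}{\lambda}\big(\mathcal F(U)+\mathbf E\Lambda^*(\lambda B)\big).$$

We construct a reversible chain $(U_t)$. Stability forces $U_t$ to lose its correlation with $B$ by time $1$. The shift inequality limits how fast this can happen.

*Proof.* We may assume that $U$ is centered and nonconstant. Write $\mathcal F=\mathcal F(U)$ and $A=\mathcal T(U,\nu)=\mathbf E\langle U,B\rangle$, so that $\mathcal F=H(\nu)+A$. Take $a$ as in (T3).

**Step 1: the chain.** Define
$$m_j(a')=\int_{\Omega_j(a')}e^{\mathcal F+a_j-\langle u_j,z\rangle}\,d\mu(z).$$
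By (T3), $m_j(a)=\rho_j$. The set $\{(z,a'):z\in\Omega_j(a')\}$ is convex, so $m_j$ is log-concave by Prékopa's theorem.

The cells $\Omega_j(a)$ are polyhedra with nonempty disjoint interiors that tile $\mathbb R^n$. Moving their facets, as in [KMT], shows that the derivative of $m_j$ at $a$ in a direction $g$ is $\sum_{k\ne j}w_{jk}(g_k-g_j)$, where
$$w_{jk}=w_{kj}=\frac1{|u_j-u_k|}\int_{\Omega_j(a)\cap\Omega_k(a)}\frac{d\nu}{dz}\,d\mathcal H^{n-1}.$$
Set $(Lg)_j=\rho_j^{-1}\sum_{k\ne j}w_{jk}(g_k-g_j)$. Log-concavity gives
$$\log\frac{m_j(a')}{\rho_j}\le(L(a'-a))_j\qquad\text{for every }a'.\tag{5.1}$$

The operator $L$ generates an irreducible Markov chain on $\{u_i\}$, reversible with respect to $\rho$. It is a discrete analogue of the mirror Langevin diffusion (compare [AC]). Let $(U_t)$ be the stationary chain with $U_0=U$. Put
$$\rho^i_t=\mathrm{Law}(U_t\mid U_0=u_i),\qquad I_t=I(U_0;U_t),\qquad f(t)=\mathbf E\langle U_t,B\rangle .$$
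Here $B$ is a function of $U_0$. By data processing, $I_t$ is nonincreasing.

**Step 2: an evolution inequality.** Given measures $\sigma_i$ of finite entropy, set
$$\theta_i(t)=\mathcal T(\rho_t^i,\sigma_i)+\langle\bar\rho^i_t,\bar\sigma_i\rangle,\qquad\Theta(t)=\sum_i\rho_i\theta_i(t).$$
We claim that for almost every $t$,
$$\Theta'(t)+\Theta(t)\ge I_t+\mathcal F-\sum_i\rho_iH(\sigma_i).\tag{5.2}$$

The number $\theta_i(t)$ is the value of (2.6) for the pair $(\rho_t^i,\sigma_i)$. This value is continuous and concave in the weights, and $\rho_t^i$ has full support for $t>0$. So $\theta_i$ is continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$.

At a point of differentiability, write $\pi=\rho^i_t$ and let $a'$ be optimal in (2.6) for $(\pi,\sigma_i)$. By (2.6) and (5.1),
$$\theta_i'=\sum_j\pi_j(La')_j\ge\sum_j\pi_j(La)_j+\sum_j\pi_j\log\frac{m_j(a')}{\rho_j}.$$
Bound $\log m_j(a')$ from below by the Gibbs principle, with test measure $\sigma_i(\cdot\mid\Omega_j(a'))$. Since $\sigma_i(\Omega_j(a'))=\pi_j$, summing gives
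$$\sum_j\pi_j\log\frac{m_j(a')}{\rho_j}\ge\mathcal F+\sum_j\pi_ja_j-\theta_i-H(\sigma_i)+\mathrm{KL}(\pi\|\rho).$$
Average over $i$ with weights $\rho_i$. The average of $\pi$ is $\rho$, and $\sum\rho_j(La)_j=\sum\rho_ja_j=0$. This proves (5.2).

**Step 3: stability forces decorrelation.** First take $\sigma_i=\nu$ for all $i$. Then $\Theta(t)=\sum_i\rho_i\mathcal T(\rho^i_t,\nu)$, which lies in $[0,A]$ by concavity. So (5.2) gives $\Theta'\ge I_t$. In particular, $I_{1/4}\le4A$.

Stability applied to $U_t$ with $W=U_0$ gives $\mathcal F\le\varepsilon I_t+H(\nu)+\Theta(t)$, that is, $A-\Theta(t)\le\varepsilon I_t$. Hence
$$I_{1/2}\le4\,(\Theta(1/2)-\Theta(1/4))\le4\varepsilon I_{1/4}\le16\varepsilon A .$$
Now apply stability to $U_0$ with $W=U_{1/2}$, and bound $\mathbf E\mathcal F(U_0\mid W)$ by (T2). We get
$$\mathcal F\le(1+\varepsilon)I_{1/2}+H(\nu)+A-\mathbf E\big\langle\mathbf E[U_0\mid U_{1/2}],B\big\rangle .$$
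By reversibility, $\mathbf E[U_0\mid U_{1/2}]=\mathbf E[U_1\mid U_{1/2}]$. By the Markov property, the last expectation is therefore $f(1)$. Thus
$$f(1)\le16\varepsilon(1+\varepsilon)A\le A/10.\tag{5.3}$$

**Step 4: shifted test measures.** Put $D=220(\mathcal F+\mathbf E\Lambda^*(\lambda B))$ and $s=10/\lambda$. By Corollary 4.3 and concavity of $\mathcal F$, there are measures $\sigma_i'$ with barycenters $\lambda B_i$ such that
$$\sum_i\rho_i\big[H(\sigma'_i)+\mathcal T(\rho_1^i,\sigma_i')\big]\le D .$$
Let $\sigma_i$ be the interpolant from $\nu$ to $\sigma_i'$ at time $s$, and define $\Theta$ using these measures. We have $\bar\sigma_i=(1-s)\bar\nu+10B_i$, so $\Theta(0)=10A$.

By (2.2), $\sum\rho_iH(\sigma_i)\le\mathcal F+sD$. So (5.2) gives $\Theta'+\Theta\ge-sD$, and therefore
$$\Theta(1)\ge10A/e-sD.$$
On the other hand, (2.5), concavity of $\mathcal T(\cdot,\nu)$ and (5.3) give
$$\Theta(1)=10f(1)+\sum_i\rho_i\mathcal T(\rho_1^i,\sigma_i)\le A+A+sD.$$
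Since $10/e>3$, we conclude that $A\le2sD$. ∎

## 6. Proofs of Theorems 5 and 1

*Proof of Theorem 5.* For $\lambda\ge\lambda_0=2C_1$ put $\beta=1-C_1/\lambda\in[\frac12,1)$. Define
$$\mathcal V(\lambda)=\inf_{W,U'}\Big\{\varepsilon I(U;W)+\mathbf E\mathcal F(\lambda U'\mid W)+\beta\,\mathbf E\Lambda\Big(\frac{U-U'}\beta\Big)\Big\},$$
where $W$ is finitely valued and $U'$ is a function of $(U,W)$.

**The infimum is attained.** For a law $\pi$ on the values of $U$, let
$$g_\lambda(\pi)=\min_{(u_i')}\Big\{\mathcal F\Big(\sum_i\pi_i\delta_{\lambda u_i'}\Big)+\beta\sum_i\pi_i\Lambda\Big(\frac{u_i-u_i'}\beta\Big)\Big\}.$$
This minimum exists by continuity and coercivity. The function $g_\lambda$ is finite and concave on a simplex, hence lower semicontinuous. The number $\mathcal V(\lambda)$ is the value at $\rho$ of the convex envelope of $\varepsilon\,\mathrm{KL}(\cdot\|\rho)+g_\lambda$. By Carathéodory's theorem it is attained, with a bound on the number of values of $W$ that does not depend on $\lambda$.

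**Optimality conditions.** Take a minimizer. Each conditional law of $\lambda U'$ given $W$ is stable, since otherwise refining $W$ would lower the objective.

Let $\nu_W$ attain $\mathcal F(\lambda U'\mid W)$. Let $A_W$ be the corresponding value of $\mathcal T$, and define $B$ conditionally on $W$. Put $\Delta=(U-U')/\beta$. Fix $W$ and $\nu_W$, and move one of the distinct values of $U'$. By (T1), optimality gives
$$\lambda B=\mathbf E[\nabla\Lambda(\Delta)\mid U',W].$$
Set $Q=\mathbf E\Lambda^*(\nabla\Lambda(\Delta))$. Jensen's inequality gives $\mathbf E\Lambda^*(\lambda B)\le Q$. Proposition 5.1 now yields
$$\mathbf EA_W\le\frac{C_1}\lambda(\mathcal V(\lambda)+Q).$$

**A differential inequality.** Increase $\lambda$ while keeping $W$, $U'$ and $\nu_W$ fixed. We have $\beta'=C_1/\lambda^2$ and
$$\partial_\beta[\beta\Lambda(x/\beta)]=-\Lambda^*(\nabla\Lambda(x/\beta)).$$
So the upper right derivative of $\mathcal V$ is at most
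$$\frac{\mathbf EA_W}\lambda-\frac{C_1}{\lambda^2}Q\le\frac{C_1}{\lambda^2}\mathcal V(\lambda).$$
Moreover, $\mathcal V(\lambda)/\lambda$ is nonincreasing, because this is true of each term of the objective. Thus $\mathcal V$ is locally of bounded variation, and the singular part of its derivative is nonpositive. Integrating gives, for all $\lambda\ge\lambda_0$,
$$\mathcal V(\lambda)\le e^{1/2}\,\mathcal V(\lambda_0)\le2\lambda_0\mathcal F(U).\tag{6.1}$$
The second inequality follows by taking $W$ constant and $U'=U$.

**The limit.** Replacing $\beta$ by $1$ can only decrease $\mathcal V$. After this replacement, $g_\lambda$ increases with $\lambda$.

If $U'$ is nonconstant, then $\mathcal F(\lambda U')\uparrow\infty$. Otherwise compactness would give a measure $\nu$ of finite entropy with $\mathcal T(U',\nu)=0$. The independent coupling would then be optimal, contrary to the description after (2.6). Hence
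$$g_\lambda(\pi)\uparrow\min_x\sum_i\pi_i\Lambda(u_i-x).$$
Increasing limits of lower semicontinuous functions commute with minimization over compact sets. So (6.1) provides $W$ and $\hat U=x(W)$ with
$$\varepsilon I(U;W)+\mathbf E\Lambda(U-\hat U)\le2\lambda_0\mathcal F(U).$$
This proves Theorem 5 with $C_2=2\lambda_0/\varepsilon$. ∎

*Proof of Theorem 1.* If $p<3$, use two points of $T$ and the comparison of the first and third moments. Let $p\ge3$, and put $S=\mathbf E\max_{t\in T}\langle t,X\rangle>0$. By (2.4), it suffices to find distinct $s,t\in T$ with $|s-t|_p\le40C_2S$.

Let $\xi$ be uniform on $T$ and put $\lambda=p/(8C_2S)$. Taking $\nu=\mu$ gives $\mathcal F(\lambda\xi)\le\lambda S$. By Theorem 5 there is $\hat\xi$ with
$$I(\xi;\hat\xi)+\mathbf E\Lambda(\lambda(\xi-\hat\xi))\le p/4 .$$
Thus $\mathbf E|\xi-\hat\xi|_p\le5p/(4\lambda)=10C_2S$.

If all distances in $T$ exceeded $40C_2S$, the point of $T$ nearest to $\hat\xi$ would equal $\xi$ with probability at least $1/2$. Fano's inequality would give $I(\xi;\hat\xi)\ge p/2-\log2>p/4$, a contradiction. ∎

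## 7. Proofs of Theorems 3 and 4

**Proposition 7.1.** Let $\mu$ be regular. Let $Y$ be finitely valued and centered, with $\log\mathbf Ee^{\langle t,Y\rangle}\le\Lambda(t)$ for all $t$. Then $\mathbf E\langle U,Y\rangle\le C_3\mathcal T(U,\mu)$ for every function $U$ of $Y$.

*Proof.* Assume $Y\ne0$, and let $\kappa>0$ be the best constant for this $Y$. On the finite-dimensional space of centered functions of $Y$, the functional $\mathcal T(\cdot,\mu)$ is continuous, homogeneous and positive away from zero. So $\kappa$ is finite and is attained at some nonconstant $U$.

By (T1), extremality gives $\mathbf E[Y\mid U]=\kappa B$, where $B$ comes from the optimal coupling of $U$ with $\mu$. Conditioning preserves the bound on the Laplace transform. So the Gibbs principle gives, for every finitely valued $\Delta$ coupled with $U$,
$$\kappa\,\mathbf E\langle\Delta,B\rangle\le I(\Delta;U)+\mathbf E\Lambda(\Delta).\tag{7.1}$$

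Put $S=\sup_{\lambda>0}\mathcal R(\lambda U)/\sqrt\lambda$. It is positive because $U$ is nonconstant. It is finite because $\mathcal R(\lambda U)$ is at most the Shannon entropy of $U$, and also at most $C_2\lambda\mathcal T(U,\mu)$.

Fix $\lambda>0$ and let $\lambda_j=4^j\lambda$ for $j\ge0$. Choose $\hat U_j$, conditionally independent given $U$, with
$$I(U;\hat U_j)+\mathbf E\Lambda(\lambda_j(U-\hat U_j))\le2S\sqrt{\lambda_j}.$$
Then $\hat U_j\to U$ in $L^1$. Apply (7.1) to $\Delta=\frac{\lambda_j}2(\hat U_{j+1}-\hat U_j)$. Conditional independence gives $I(\Delta;U)\le I(U;\hat U_j)+I(U;\hat U_{j+1})$. Since $\Lambda$ is even and convex, we obtain
$$\kappa\,\mathbf E\langle\hat U_{j+1}-\hat U_j,B\rangle\le12S/\sqrt{\lambda_j}.$$
Put $W=\hat U_0$. Applying (7.1) to $\Delta=\lambda(W-\mathbf E[U\mid W])$ and using Jensen's inequality gives
$$\kappa\,\mathbf E\langle W-\mathbf E[U\mid W],B\rangle\le2S/\sqrt\lambda.$$
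Summing these estimates,
$$\mathbf E\langle U-\mathbf E[U\mid W],B\rangle\le\frac{26S}{\kappa\sqrt\lambda}.\tag{7.2}$$

Now let $M\ge1$. Apply Theorem 5 conditionally on $W$, and bound $\mathcal F$ using (T2) with $\nu=\mu$. With the chain rule and (7.2), this gives
$$\begin{aligned}\mathcal R(M\lambda U)&\le I(U;W)+C_2\,\mathbf E\mathcal F(M\lambda U\mid W)\\&\le(1+C_2)I(U;W)+C_2M\lambda\,\mathbf E\langle U-\mathbf E[U\mid W],B\rangle\\&\le S\sqrt\lambda\,\big(2(1+C_2)+26C_2M/\kappa\big).\end{aligned}$$
Divide by $S\sqrt{M\lambda}$ and take the supremum over $\lambda$:
$$1\le\frac{2(1+C_2)}{\sqrt M}+\frac{26C_2\sqrt M}{\kappa}.$$
The choice $\sqrt M=4(1+C_2)$ gives $\kappa\le C_3:=208\,C_2(1+C_2)$. ∎

From now on $\mu$ need not be regular.

*Proof of Theorem 3.* The vector $Y$ lies in the span of the support of $\mu$, so we may assume $\mu$ has a density. Conditioning $Y$ on a finite $\sigma$-field preserves the hypothesis. By martingale convergence and Fatou's lemma, we may therefore assume $Y$ is finitely valued.

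There is then $p_0$ with $\|\langle t,Y\rangle\|_\infty\le2\|\langle t,Y\rangle\|_{p_0}$ for all $t$. So for small $\eta$, the regular approximation $X_\eta\sim\mu_\eta$ satisfies
$$\|\langle t,Y\rangle\|_p\le3\|\langle t,X_\eta\rangle\|_p\qquad\text{for all }t\text{ and all }p\ge1.$$
Let $Y'$ be an independent copy of $Y$. Jensen's inequality and comparison of even moments give
$$\mathbf Ee^{\langle t,Y\rangle}\le\mathbf Ee^{\langle t,Y-Y'\rangle}\le\mathbf Ee^{6\langle t,X_\eta\rangle}.$$
Apply Proposition 7.1 to $Y/6$ and let $\eta\to0$. We get $\mathbf E\langle U,Y\rangle\le6C_3\mathcal T(U,\mu)$ for every function $U$ of $Y$.

Take $U$ to be a subgradient of $\phi$ at $Y$, and couple $X$ optimally with $U$. Then
$$\mathbf E\phi(6C_3X)\ge\mathbf E\phi(Y)+\mathbf E\langle U,6C_3X-Y\rangle\ge\mathbf E\phi(Y).\qquad∎$$

*Proof of Theorem 4.* Put
$$\phi(x)=\max_{s,t\in T}\langle s-t,x\rangle,\qquad \Xi_m(x)=\log\int e^{\langle v,x\rangle-\Lambda(v)}\,dm(v).$$
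The Gibbs principle gives $\langle t,x\rangle\le\|t\|_m\max(1,\Xi_m(x))$. Since $\mathbf Ee^{\Xi_m(X)}\le1$, we have $\mathbf E\max(1,\Xi_m(X))\le2$. This proves the upper bound.

For the lower bound we may assume $\phi$ is a norm, by adding to $T$ points arbitrarily close to one of its elements. Let $S=\mathbf E\phi(X)$. We may assume $S>0$, since the case $X=0$ is immediate.

Suppose $\mathbf Ee^{\langle v,Y\rangle-\Lambda(v)}\le3$ for all $v$. By (2.4) and the remark following it, $\|\langle t,Y\rangle\|_p\le C\|\langle t,X\rangle\|_p$ for all $t$ and $p$. Theorem 3, applied to $Y/C$ multiplied by an independent random sign, gives $\mathbf E\phi(Y)<C_4S$.

Hence no such $Y$ takes all its values in the compact set $\Sigma=\{\phi=C_4S\}$. Apply the minimax theorem to probability measures on $\Sigma$ and finitely supported probability measures $m$ on $\{\Lambda<\infty\}$. It yields such an $m$ with $\Xi_m>1$ on $\Sigma$. Since $\Xi_m$ is convex and $\Xi_m(0)\le0$,
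$$\{\Xi_m\le1\}\subset\{\phi\le C_4S\}.$$
The Legendre transform of $\Xi_m$ is
$$\Xi_m^*(y)=\inf_{\bar\pi=y}\Big\{\mathrm{KL}(\pi\|m)+\int\Lambda\,d\pi\Big\}.$$
So the support function of $\{\Xi_m\le1\}$ is $\inf_{r>0}r(1+\Xi_m^*(t/r))=\|t\|_m$. It follows that $\|s-t\|_m\le C_4S$ for all $s,t\in T$. ∎
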